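\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,bm,hyperref}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\H}{\mathcal H}
\renewcommand{\L}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathscr F}
\newcommand{\1}{\mathbf 1}
\renewcommand{\d}{\mathrm d}
\renewcommand{\epsilon}{\varepsilon}
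\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}

\title{Invariant measures for the hyperbolic and parabolic $P(\Phi)_2$ models on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the damped nonlinear wave equation and the nonlinear heat equation on $\R^2$, with a Wick-ordered polynomial nonlinearity and space-time white noise forcing. We prove that every invariant measure with uniformly bounded local moments is a $P(\Phi)_2$ Gibbs measure, tensorised with white noise in the hyperbolic case. We assume neither translation invariance nor smallness of the coupling, so the regime of phase coexistence is included. As a consequence, pure phases are ergodic, and uniqueness of the Gibbs measure implies unique ergodicity in this class. The proof turns Tolomeo's Girsanov argument into a bound on local entropies, and combines it with a continuum version of the Holley--Stroock inequality.
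\end{abstract}

\noindent{\small\textbf{Keywords}: stochastic quantisation; stochastic nonlinear wave equation; Gibbs measure; ergodicity; relative entropy.\\
\textbf{Mathematics Subject Classification}: 60H15, 35L71, 37A25, 81T08.}

\section{Introduction}
Consider the equations
\begin{align}
u_{tt}+u_t+(1-\Delta)u+\wick{p(u)}&=\sqrt2\,\xi, \label{wave}\\
u_t+(1-\Delta)u+\wick{p(u)}&=\sqrt2\,\xi, \label{heat}
\end{align}
on the whole plane. Here $\xi$ is a space-time white noise on $\R\times\R^2$, and $p=P'$, where $P$ is a polynomial of degree $2k\ge2$ with positive leading coefficient. The colons denote Wick ordering.

These are the kinetic and the overdamped Langevin equations for the formal measure
\[
\d\rho(u)\ \text{``}=\text{''}\ \exp\Big(-\int\wick{P(u)}-\frac12\int u^2+|\nabla u|^2\Big)\,\d u .
\]
On a torus this expression defines one measure. On the plane it may describe several, because of the phase transition of Glimm, Jaffe and Spencer \cite{GJS}. We therefore say that a probability measure $\rho$ on $\mathcal D'(\R^2)$ is a \emph{Gibbs measure} if $u$ and $\wick{p(u)}$ are defined in $L^1(\rho)$ when tested against $C_c^\infty$, and
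\begin{equation}\label{gibbs}
\int\partial_hG\,\d\rho=\int G(u)\,\dual{(1-\Delta)u+\wick{p(u)}}{h}\,\d\rho(u)
\end{equation}
for every $h\in C_c^\infty(\R^2)$ and every cylinder function $G$. This is the differential form of the Dobrushin--Lanford--Ruelle equations, see \cite{GRS,AKR}. The Gibbs measures form a convex set, whose extreme points are the \emph{pure phases}.

Our goal is to show that \eqref{wave} and \eqref{heat} have no equilibria other than these.

On a torus, the question is one of unique ergodicity. For \eqref{heat} it was answered in \cite{RZZ,TW}. For hyperbolic equations the strong Feller property fails, and Tolomeo \cite{T20} found a way around this in the nonsingular case. He later proved that the Gibbs measure is the only invariant measure of \eqref{wave} on $\mathbb T^2$ for which $\wick{p(u)}$ has a finite first moment \cite{T23}. The underlying flow was built in \cite{GKO,GKOT}. See \cite{Cz} for mean-field equations, and \cite{BDL} for convergence rates in $L^2$ of the Gibbs measure.

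Much less is known on the plane. Invariant Gibbs dynamics for wave equations were constructed in \cite{OTWZ,BL}, but we know of no result that restricts the other invariant measures of \eqref{wave}. For \eqref{heat}, global solutions were built in \cite{MW}. Bauerschmidt, Dagallier and Weber \cite{BDW} proved that the quartic model has a unique invariant measure as long as the susceptibility is finite. Their proof uses a volume-independent log-Sobolev inequality, which is not available when phases coexist.

For lattice systems there is a theory that covers all temperatures. Holley and Stroock \cite{HS}, refining \cite{Ho}, proved that every stationary measure of a stochastic Ising model in dimension at most two is a Gibbs state. Fritz \cite{F82,F86} extended the method to diffusions and to anharmonic crystals with noise. We prove the counterpart of this theorem for the singular equations above. In the statement, \emph{tempered} means that local norms of the solution have finite moments, uniformly in space (Definition \ref{def}).

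\begin{Theorem}\label{main}
Let $u$ be a tempered stationary solution of \eqref{wave} or of \eqref{heat}. Then the law of $u(0)$ is a Gibbs measure. In the case of \eqref{wave}, $u_t(0)$ is a white noise independent of $u(0)$.
\end{Theorem}

We write $\bm u=(u,u_t)$ for the state of \eqref{wave}, and $\bm u=u$ for that of \eqref{heat}.

\begin{Corollary}\label{cor}
\textup{(i)} If there is only one Gibbs measure with uniformly bounded local moments, then all tempered stationary solutions have the same law at a fixed time.

\textup{(ii)} Let $u$ be a tempered stationary solution such that the law of $u(0)$ is a pure phase. Then, for every bounded measurable $F$,
\[
\lim_{T\to\infty}\frac1T\int_0^TF(\bm u(t))\,\d t=\E F(\bm u(0))\qquad\text{a.s.}
\]
\end{Corollary}

Part (i) reduces unique ergodicity to a static problem, for which see for instance \cite{AHZ}. For the parabolic dynamics associated to a Dirichlet form, part (ii) goes back to \cite{AKR}.

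\begin{Remark}
For the quartic version of \eqref{heat}, temperedness is not a restriction, because solutions obey local bounds that do not depend on the initial data \cite{GH,BDW}. For \eqref{wave} no such bound is known, and temperedness is a genuine hypothesis, similar to the moment condition in \cite{T23}. We do not remove it. For limits of periodic Gibbs measures it follows from the usual volume-independent bounds on Wick powers. None of the facts in this remark is used in the proofs.
\end{Remark}

Our starting point is the main idea of \cite{T20}. There, the solution differs from the linear one by an element of the Cameron--Martin space. Such a difference can be produced by shifting the noise, so Girsanov's theorem compares the nonlinear process with the Gaussian one. The argument of \cite{T20} then ends with a 0--1 law on the quotient by the Cameron--Martin space.

Two things change here. First, no 0--1 law can identify the invariant measure on the plane, since the phases differ at spatial infinity. We use the comparison quantitatively instead: the cost of the shift bounds the relative entropy of the solution in a disc. Second, the remainder misses the Cameron--Martin space by a power of a logarithm. The dimension two is critical for the Holley--Stroock argument, which cannot absorb this loss. We reduce the loss by shifting only the low frequencies at first, and by letting the damping erase the others.

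Shifting only the low frequencies is also the mechanism of the coupling in \cite{T23}, and delaying a shift in time appears in \cite{MRS}. The final summation over scales is that of \cite{HS,F82}. The new ingredients are the entropy bound of Proposition \ref{entropy} and the boundary identity of Lemma \ref{balance}, which does not see the ultraviolet singularity.

\subsection{Structure of the argument and organisation of the paper}
The two equations are treated at the same time.
\begin{itemize}
\item In the rest of this section, we define stationary solutions and introduce a truncated nonlinearity.
\item Section 2 contains the estimates on the Gaussian field and on the truncated nonlinearity.
\item In Section 3, for a large $R$, we approximate the solution by a stationary process $Z$ on a torus of size comparable to $R$. On a large disc, $Z$ solves the truncated equation up to an error that is small in $L^2$.
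\item In Section 4, we steer the linear solution to $Z$. We deduce that the entropy of $Z$ in the disc of radius $r$ is $O(r^2\sqrt{\log R})$, for $\sqrt R\le r\le R$.
\item In Section 5, we show that the entropy produced in a disc equals a flux through its boundary, up to a small error. Averaging over the radius gains a factor $\log R$. Hence the entropy production vanishes as $R\to\infty$, which gives \eqref{gibbs}.
\end{itemize}

\subsection{Mild formulation}
Let $A=1-\Delta$. We set
\[
\L=\partial_t^2+\partial_t+A,\qquad S(t)=e^{-t/2}\frac{\sin(t\sqrt{A-1/4})}{\sqrt{A-1/4}},\qquad \H^s=H^s\times H^{s-1}
\]
in the hyperbolic case, and $\L=\partial_t+A$, $S(t)=e^{-tA}$, $\H^s=H^s$ in the parabolic case. For a function $a$ of space-time, $\bm a$ stands for $(a,a_t)$ in the first case and for $a$ in the second. The Duhamel operator is
\[
\I f(t)=\int_{-\infty}^tS(t-t')f(t')\,\d t'.
\]

Let $B_r$ be the open disc of radius $r$ centred at $0$. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. For a random distribution $f$ and $D\subseteq\R^2$, let
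\[
\norm f_{s,q,D}=\sup_{x\in D}\big(\E\norm{\chi(\cdot-x)f}_{H^s}^q\big)^{1/q},\qquad \norm f_{s,q}=\norm f_{s,q,\R^2}.
\]
For bold letters we use $\H^s$ in place of $H^s$. If $f$ depends on time and no time is specified, we also take the supremum in time.

\begin{Lemma}\label{linear}
There is $c>0$ such that, for $-1\le s\le0$, $q\ge1$, $r>0$ and $d\ge10$,
\[
\norm{\bm S(t)f}_{s+1,q,B_r}\les t^{-\frac12}e^{-\frac t8}\big(\norm f_{s,q,B_{r+d}}+e^{-cd}\norm f_{s,q}\big).
\]
In particular, $\norm{\bm\I f}_{s+1,q,B_r}\les\norm f_{s,q,B_{r+d}}+e^{-cd}\norm f_{s,q}$ and $\norm{\bm\I f}_{s+1,q}\les\norm f_{s,q}$.
\end{Lemma}
\begin{proof}
Split $f$ with a partition of unity at unit scale. In the hyperbolic case, $\bm S(t):H^s\to\H^{s+1}$ has norm $O(e^{-t/2})$. By finite speed of propagation, only $O(1+t^2)$ pieces affect a given unit disc, and those at distance $d$ do so only if $t\ge d-O(1)$. In the parabolic case, $S(t):H^s\to H^{s+1}$ has norm $O(t^{-1/2}e^{-t/2})$. A piece at a large distance $d'$ contributes $O(e^{-t-c(d')^2/t})$ times its norm, by the Gaussian bounds on the heat kernel and its derivatives. Summing over the pieces gives the result.
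\end{proof}

Let $(\mathscr G_t)_{t\in\R}$ be a complete filtration with respect to which $\xi$ is a white noise, and let $\Psi=\sqrt2\,\I\xi$ be the stationary linear solution. At a fixed time, $\Psi$ is the Gaussian field with covariance $A^{-1}$. Following Da Prato and Debussche \cite{DPD}, for $u=\Psi+w$ we set
\begin{equation}\label{wickdef}
\wick{p(u)}=\sum_{j}\frac{p^{(j)}(w)}{j!}\,\wick{\Psi^j}.
\end{equation}

\begin{Definition}\label{def}
A \emph{tempered stationary solution} is an adapted process $u=\Psi+w$, stationary in time, such that
\[
w=-\I(\wick{p(u)})\qquad\text{and}\qquad\norm w_{1-\epsilon,q}<\infty\quad\text{for all }\epsilon>0,\ q<\infty .
\]
\end{Definition}

By Lemmas \ref{linear} and \ref{nonlinear}, the bound on $w$ amounts to $\norm{\wick{p(u)}}_{-\epsilon,q}<\infty$ for all $\epsilon$ and $q$. The equation expresses $\xi$ in terms of $u$, so the pair $(u,\xi)$ is also stationary. We fix such a solution for the rest of the paper.

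\subsection{Truncated system}
Let $\varphi\in C_c^\infty(B_1)$ be even and nonnegative with integral one, and let $J_M$ be the convolution with $\varphi_M=M^2\varphi(M\cdot)$. For $M\ge1$ and $0\le\sigma\le1$,
\begin{equation}\label{moll}
\norm{J_Mf}_{s+\sigma,q}\les M^\sigma\norm f_{s,q},\qquad\norm{f-J_Mf}_{s-\sigma,q}\les M^{-\sigma}\norm f_{s,q}.
\end{equation}
The same bounds hold on a disc, if the disc on the right is enlarged by a constant.

For $K\ge3$, let $\ell=\log K$ and $\sigma_K=\E|J_K\Psi(t,x)|^2\les\ell$. Let $\tilde P_K(y)$ be obtained from $P(y)$ by replacing each $y^j$ with the Hermite polynomial $\mathrm{He}_j(y;\sigma_K)$. Fix $\chi_0\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and define
\[
P_K(y)=\chi_0(y/K)\tilde P_K(y),\qquad p_K=P_K',\qquad N_K(u)=J_K\,p_K(J_Ku).
\]
For fixed $K$, the force $N_K$ is bounded and has range $2/K$. Uniformly in $K$,
\begin{equation}\label{pointwise}
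|P_K(y)|+|p_K(y)|+|p_K'(y)|\les(|y|+\sqrt\ell)^{2k}.
\end{equation}

We also need a periodic version of the noise. Let $Q=[-8R,8R]^2$, and let $\mathbb T_R$ be the corresponding torus. Functions on $\mathbb T_R$ are identified with periodic functions on $\R^2$. Let $\xi^R$ be the periodic extension of $\xi|_{\R\times Q}$, and let $\Psi^R=\sqrt2\,\I\xi^R$. We denote by $\mu$ the law of $\bm\Psi^R(0)$. It is the Gaussian measure with Cameron--Martin space $\H^1(\mathbb T_R)$.

\subsection{Notation}
A \emph{cylinder function} is a function in $C_b^\infty$ of finitely many pairings of the state with elements of $C_c^\infty(\R^2)$. We write $\mathcal C^s=B^s_{\infty,\infty}$, and $\Ent(\cdot|\cdot)$ for relative entropy.

Implicit constants may depend on $P$, on $\epsilon$ and $q$, and on the bounds in Definition \ref{def}. They never depend on $R$, $K$, $M$, $r$ or on time. A random field $a$, possibly depending on these parameters, is \emph{admissible} if $\norm a_{1-\epsilon,q}\les1$ for all $\epsilon>0$ and $q<\infty$.

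\section{Stochastic objects}
In this section we collect the estimates on the truncated nonlinearity. They express that it is bounded in negative Sobolev norms, while in $L^2$ it is bounded and Lipschitz up to powers of $\ell$.

\subsection{Stochastic convolution}
\begin{Lemma}\label{gauss}
Let $\Theta\in\{\Psi,\Psi^R\}$, $j\le2k$, $\epsilon>0$ and $q<\infty$. There is $c>0$ such that, uniformly in $x\in\R^2$,
\begin{align}
\E\norm{\chi(\cdot-x)\mathrm{He}_j(J_K\Theta;\sigma_K)}^q_{\mathcal C^{-\epsilon}}&\les1,\label{g1}\\
\E\norm{\chi(\cdot-x)\big(\mathrm{He}_j(J_K\Psi;\sigma_K)-\wick{\Psi^j}\big)}^q_{\mathcal C^{-1/8}}&\les K^{-cq}.\label{g2}
\end{align}
Moreover,
\begin{equation}\label{g3}
\E|J_K(\Psi-\Psi^R)(t,x)|^q\les(Ke^{-cR})^q\qquad\text{for }x\in B_{5R},
\end{equation}
and $\dual{\bm\Psi-\bm\Psi^R}{f}\to0$ in $L^2(\P)$ as $R\to\infty$, for every test function $f$.
\end{Lemma}
\begin{proof}
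At bounded distances, the covariance of $J_K\Theta$ is $O(1+\log_+|x-y|^{-1})$, uniformly in $K$ and $R$. Its variance is $\sigma_K+O(1)$, so $\mathrm{He}_j(J_K\Theta;\sigma_K)$ is a combination of its Wick powers with bounded coefficients. Then \eqref{g1} and \eqref{g2} are the standard bounds for Wick powers of a log-correlated field, see \cite{DPD,MW,GKO}.

The variable in \eqref{g3} is the integral of $\sqrt2\,S(t-t')\varphi_K(x-y)$ against $\xi-\xi^R$, which vanishes on $Q$. Let $n\in\mathbb Z^2\setminus\{0\}$. On the cell $Q+16Rn$, this kernel has $L^2(\d t'\d y)$ norm $O(Ke^{-cR|n|})$, by the argument of Lemma \ref{linear}. Summing over $n$ gives \eqref{g3}. The last claim is proved in the same way, with $f$ in place of $\varphi_K$.
\end{proof}

\subsection{The truncated nonlinearity}
\begin{Lemma}\label{nonlinear}
Let $X=\Theta+a$ and $X'=\Theta'+a'$, where $\Theta,\Theta'\in\{\Psi,\Psi^R\}$ and $a,a'$ are admissible. Then
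\begin{gather}
\norm{N_K(X)}_{-\epsilon,q}+\norm{P_K(J_KX)}_{-\epsilon,q}\les1,\label{n1}\\
\norm{N_K(X)}_{0,q}+\sup_x\norm{p_K(J_KX)}_{L^q(\P;L^4(x+B_1))}\les\ell^k,\label{n2}\\
\norm{N_K(X)-N_K(X')}_{0,q,B_r}\les\ell^k\big(\norm{a-a'}_{\frac12,2q,B_{r+5}}+Ke^{-cR}\big)\label{n3}
\end{gather}
for $r\le4R$. If $\Theta=\Theta'$, then \eqref{n3} holds for all $r$ and without the last term. Finally, there is $c_0=c_0(k)>0$ such that
\begin{equation}\label{n4}
\norm{N_K(\Psi+a)-\wick{p(\Psi+a)}}_{-\frac12,q}\les K^{-c_0}.
\end{equation}
\end{Lemma}
\begin{proof}
By Sobolev embedding and Gaussianity, all local $L^{q'}$ norms of $J_KX$, for $q'<\infty$, have $L^q(\P)$ norm $O(\sqrt\ell)$. With \eqref{pointwise}, this gives \eqref{n2}. We obtain \eqref{n3} from \eqref{pointwise}, the mean value theorem, H\"older's inequality, the embedding $H^{1/2}\subset L^4$ and \eqref{g3}.

The cutoff $\chi_0$ changes $\tilde P_K$ and its derivative by $O(K^{-1}(|y|+\sqrt\ell)^{2k+1})$. Its effect in the norm $\norm\cdot_{0,q}$ is therefore $O(K^{-1/2})$, and we may remove it in \eqref{n1} and \eqref{n4}. We then expand
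\[
\tilde P_K(J_KX)=\sum_j\frac{P^{(j)}(J_Ka)}{j!}\,\mathrm{He}_j(J_K\Theta;\sigma_K),
\]
and likewise for the derivative. For $0<\epsilon\le\frac12$ and $1\le n\le2k$, we have the product estimates
\[
\norm{fg}_{H^{-\epsilon}}\les\norm f_{\mathcal C^{-\epsilon/2}}\norm g_{H^{1/2}},\qquad
\norm{a_1\cdots a_n}_{H^{1/2}}\les\prod_i\norm{a_i}_{H^{1-\frac1{4k}}}.
\]
After localisation, these and \eqref{g1} give \eqref{n1}. For \eqref{n4}, we compare the expansion with \eqref{wickdef} one factor at a time. We use \eqref{g2}, the bound $\norm{a-J_Ka}_{1-\frac1{4k},q}\les K^{-\frac1{8k}}$, and \eqref{moll} with $\sigma=\frac14$ for the outer mollifier.
\end{proof}

In particular, $\wick{p(u)}$ is the limit of $N_K(u)$, and so it is a function of $u$ alone.

\section{Approximation by a periodic process}
The difference $\wick{p(u)}-N_K(u)$ is small only in negative norms, while an entropy argument needs an error that is small in $L^2$. We obtain one by passing through the linear equation once.

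From now on $R$ is large, and $K=R^{N_0}$ with $N_0=\max(5,3/c_0)$. Thus $\ell\sim\log R$. Let $\theta\in C_c^\infty(B_{7R})$ be equal to $1$ on $B_{6R}$, with derivatives bounded uniformly in $R$. We define, on $\mathbb T_R$,
\[
b=\theta N_K(u),\qquad z=-\I b,\qquad Z=\Psi^R+z .
\]
The process $(Z,b)$ is stationary and adapted, and
\begin{equation}\label{Zeq}
\L Z+b=\sqrt2\,\xi^R.
\end{equation}
For fixed $R$, the norms $\norm b_{L^2(\mathbb T_R)}$ and $\norm{\bm z}_{\H^1(\mathbb T_R)}$ are bounded by a deterministic constant.

\begin{Proposition}\label{approx}
For all $\epsilon>0$ and $q<\infty$,
\begin{gather}
\norm b_{-\epsilon,q}+\norm{\bm z}_{1-\epsilon,q}\les1,\qquad\norm b_{0,q}+\norm{\bm z}_{1,q}\les\ell^k,\label{a1}\\
\norm{b-N_K(Z)}_{0,q,B_{4R}}\les R^{-2}.\label{a2}
\end{gather}
Moreover, when tested against a fixed test function, $\bm Z(0)\to\bm u(0)$ and $b(0)\to\wick{p(u(0))}$ in $L^2(\P)$ as $R\to\infty$.
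\end{Proposition}
\begin{proof}
The bounds \eqref{a1} follow from \eqref{n1}, \eqref{n2} and Lemma \ref{linear}. We have $z-w=\I(\wick{p(u)}-b)$, and $b=N_K(u)$ on $B_{6R}$. By \eqref{n4} and Lemma \ref{linear} with $d=R/2$,
\[
\norm{\bm z-\bm w}_{\frac12,q,B_{5R}}\les K^{-c_0}+e^{-cR}\les R^{-3}.
\]
Applying \eqref{n3} to $u=\Psi+w$ and $Z=\Psi^R+z$ gives \eqref{a2}. The last claim follows from this display, \eqref{n4} and Lemma \ref{gauss}.
\end{proof}

\section{Invariance and entropy}
Let $\F_r$ be the $\sigma$-algebra generated by the pairings of the state with $C_c^\infty(B_r)$. In this section we bound
\[
H_r=\Ent\big(\Law(\bm Z(0))|_{\F_r}\,\big|\,\mu|_{\F_r}\big).
\]
Removing the whole force $b$ by Girsanov's theorem would give $r^2\ell^{2k}$, which is too large. We will instead compare $Z$ with a nonlinear equation whose invariant measure is known.

For a bounded measurable function $\eta$ on $\mathbb T_R$, let
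\[
\V_\eta(u)=\int\eta\,P_K(J_Ku),\qquad \V_\eta'(u)=J_K\big(\eta\,p_K(J_Ku)\big).
\]
The functional $\V_\eta$ is bounded. Its $L^2$ gradient $\V_\eta'$ is bounded and Lipschitz from $H^{-1}$ to $L^2$.

\begin{Lemma}\label{girsanov}
Let $U$ be an adapted process on $[0,T]\times\mathbb T_R$ such that $\bm U(0)$ has law $\mu$ and
\[
\L U+\V_\eta'(U)=\sqrt2\,\xi^R+h,
\]
where $h$ is adapted and bounded in $L^2(\mathbb T_R)$. Then
\[
\Ent(\Law(\bm U(T))|\mu)\le\E\V_\eta(U(0))-\E\V_\eta(U(T))+\frac14\E\int_0^T\norm{h}_{L^2}^2\,\d t .
\]
\end{Lemma}
\begin{proof}
Let $\nu=\mathcal Z^{-1}e^{-\V_\eta}\mu$. The equation with $h=0$ is globally well posed, since the force is Lipschitz, and it preserves $\nu$. To see the latter, compose $\V_\eta$ with a projection on finitely many Fourier modes. The equation then splits into a finite dimensional Langevin equation and a linear equation, and invariance is classical. By Gronwall's inequality we can remove the projection, as in \cite[Section 4]{T20}.

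Let $\mathcal E$ be the Girsanov density under which $\xi^R+h/\sqrt2$ is a white noise, and set
\[
\d\mathbb Q=\mathcal Z^{-1}e^{-\V_\eta(U(0))}\,\mathcal E\,\d\P.
\]
Under $\mathbb Q$, the process $U$ solves the equation with $h=0$ and starts from $\nu$, so $\bm U(T)$ has law $\nu$. Entropy decreases under measurable maps, so
\[
\Ent(\Law(\bm U(T))|\nu)\le\Ent(\P|\mathbb Q)=\log\mathcal Z+\E\V_\eta(U(0))+\frac14\E\int_0^T\norm h_{L^2}^2\,\d t.
\]
The left hand side equals $\Ent(\Law(\bm U(T))|\mu)+\E\V_\eta(U(T))+\log\mathcal Z$.
\end{proof}

Fix a smooth $\alpha:\R\to[0,1]$ with $\alpha=0$ on $(-\infty,0]$ and $\alpha=1$ on $[1,\infty)$. The commutator $[\L,\alpha]f$ equals $2\alpha'f_t+(\alpha''+\alpha')f$ in the hyperbolic case and $\alpha'f$ in the parabolic one. In both cases,
\begin{equation}\label{comm}
\norm{[\L,\alpha]f}_{0,q,D}\les\norm{\bm f}_{1,q,D}.
\end{equation}
Applying Lemma \ref{girsanov} with $\eta=0$, $T=1$ and $U=\Psi^R+\alpha z$, we obtain
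\begin{equation}\label{finite}
\Ent(\Law(\bm Z(0))|\mu)<\infty.
\end{equation}
The next lemma builds a cheaper path from $\Psi^R$ to $Z$.

\begin{Lemma}\label{path}
There is an adapted admissible process $a$ on $[0,\ell+1]\times\mathbb T_R$ such that $\bm a(0)=0$, $\bm a(\ell+1)=\bm z(\ell+1)$, and
\begin{gather}
\norm{\bm a}_{1,2}+\norm{\L a}_{0,2}\les\ell^k,\label{p1}\\
\int_0^{\ell+1}\norm{\big(\L a+N_K(\Psi^R+a)\big)(t)}^2_{0,2,B_{R+2}}\,\d t\les\sqrt\ell.\label{p2}
\end{gather}
For fixed $R$, the norms $\norm{\bm a}_{\H^1}$ and $\norm{\L a}_{L^2}$ are bounded by a deterministic constant.
\end{Lemma}
\begin{proof}
Let $M=\ell^{8k+4}$ and $\delta=\ell^kM^{-1/4}=\ell^{-k-1}$. We switch on the low frequencies of $z$ by hand, and let the high frequencies follow the force that this creates:
\[
a^0=\alpha(t)J_Mz,\qquad g=N_K(\Psi^R+a^0),\qquad a^1=-(1-J_M)\I(\1_{t\ge0}\,g).
\]
Set $\tilde a=a^0+a^1$ and
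\[
a=\tilde a+\alpha(t-\ell)(z-\tilde a).
\]
The values at times $0$ and $\ell+1$ are as required. By \eqref{a1}, $a^0$ is admissible. Hence $\norm g_{-\epsilon,q}\les1$ and $\norm g_{0,q}\les\ell^k$ by Lemma \ref{nonlinear}. By Lemma \ref{linear}, $a^1$ and $a$ are admissible too. The bound \eqref{p1} and the deterministic bounds follow from the corresponding bounds on $b$ and $g$, Lemma \ref{linear} and \eqref{comm}.

It remains to prove \eqref{p2}. By \eqref{moll} and Lemma \ref{linear},
\[
\norm{a^1}_{\frac12,q}+\norm{z-J_Mz}_{\frac12,q}\les M^{-1/4}.
\]
Therefore \eqref{n3} and \eqref{a2} give
\begin{equation}\label{gclose}
\begin{gathered}
\norm{N_K(\Psi^R+\tilde a)-g}_{0,q}\les\delta,\\
\norm{(g-b)(t)}_{0,q,B_{4R}}\les\delta\quad\text{for }t\ge1 .
\end{gathered}
\end{equation}
For $t\ge0$, the residual of $\tilde a$ is
\[
\tilde e:=\L\tilde a+N_K(\Psi^R+\tilde a)=J_M(g-\alpha b)+[\L,\alpha]J_Mz+\big(N_K(\Psi^R+\tilde a)-g\big).
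\]
We estimate the residual of $a$ on three intervals. On the first two, $a=\tilde a$.

\emph{The interval $[0,1]$.} Take $\epsilon=1/(32k+16)$. By \eqref{moll}, \eqref{a1}, \eqref{comm} and \eqref{gclose},
\[
\norm{\tilde e(t)}_{0,2}\les M^\epsilon=\ell^{1/4}.
\]

\emph{The interval $[1,\ell]$.} For every $t\ge1$ the commutator vanishes and $\alpha=1$. By \eqref{gclose}, $\norm{\tilde e(t)}_{0,2,B_{3R}}\les\delta$. This interval contributes $O(\ell\delta^2)=O(1)$.

\emph{The interval $[\ell,\ell+1]$.} For $t\ge1$ we have
\[
\tilde a-z=(1-J_M)\I(b-\1_{t\ge0}\,g).
\]
We split the time integral at $t'=1$. Before that time we use the bound $\ell^k$ on $b$ and $g$, and after it we use \eqref{gclose}. Lemma \ref{linear} gives, for $t\in[\ell,\ell+1]$,
\begin{equation}\label{aclose}
\norm{(\tilde{\bm a}-\bm z)(t)}_{1,q,B_{2R}}\les\ell^ke^{-\ell/8}+\delta+\ell^ke^{-cR}\les\delta .
\end{equation}
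Writing $\alpha_\ell=\alpha(t-\ell)$, we have
\begin{align*}
\L a+N_K(\Psi^R+a)={}&(1-\alpha_\ell)\big(\tilde e+N_K(\Psi^R+a)-N_K(\Psi^R+\tilde a)\big)\\
&+\alpha_\ell\big(N_K(\Psi^R+a)-b\big)+[\L,\alpha_\ell](z-\tilde a).
\end{align*}
By \eqref{aclose}, \eqref{n3}, \eqref{a2} and \eqref{comm}, each term is $O(\ell^k\delta)=O(1)$ in the norm $\norm\cdot_{0,2,B_{R+2}}$.

Adding the three contributions proves \eqref{p2}.
\end{proof}

\begin{Proposition}\label{entropy}
For $\sqrt R\le r\le R$, we have $H_r\les r^2\sqrt{\log R}$.
\end{Proposition}
\begin{proof}
Let $\eta\in C_c^\infty(B_{r+4})$ be equal to $1$ on $B_{r+3}$, with derivatives bounded uniformly in $r$. We apply Lemma \ref{girsanov} with $T=\ell+1$ and $U=\Psi^R+\eta a$. The control is
\[
h=\eta\,\L a-2\nabla\eta\cdot\nabla a-a\Delta\eta+\V_\eta'(U).
\]
It equals $\L a+N_K(\Psi^R+a)$ on $B_{r+2}$, and it vanishes outside $B_{r+5}$. On the annulus in between, which has area $O(r)$, we use \eqref{p1} and \eqref{n2}. Since $r\ge\sqrt R$,
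\[
\E\int_0^T\norm h^2_{L^2}\,\d t\les r^2\sqrt\ell+r\,\ell^{2k+1}\les r^2\sqrt\ell .
\]
The field $\eta a$ is admissible. By \eqref{n1} and a partition of unity, $|\E\V_\eta(U(t))|\les r^2$ for every $t$. Hence $\Ent(\Law(\bm U(T))|\mu)\les r^2\sqrt\ell$. Finally, $\bm U(T)=\bm Z(T)$ on $B_r$, and $Z$ is stationary.
\end{proof}

\section{Ergodicity}
In this section we show that $Z$ almost satisfies an integration by parts formula. For $h\in C_c^\infty(\R^2)$ and a cylinder function $G$, define at time $0$
\[
D_R(G,h)=
\begin{cases}
\E\big[\partial_{(0,h)}G(\bm Z)-\dual{Z_t}hG(\bm Z)\big]&\text{for \eqref{wave}},\\[2pt]
\E\big[\partial_hG(Z)-\dual{AZ+b}hG(Z)\big]&\text{for \eqref{heat}}.
\end{cases}
\]

\begin{Proposition}\label{defect}
If $h$ and the test functions defining $G$ are supported in $B_{\sqrt R}$, then
\[
|D_R(G,h)|\les(\log R)^{-1/4}\norm G_{L^\infty}\norm h_{L^2}.
\]
\end{Proposition}

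\subsection{Entropy flux through a circle}
We begin with a deterministic lemma. Let $0<r\le R$, and let $Q_r$ be the orthogonal projection in $\H^1(\mathbb T_R)$ whose kernel consists of the elements that vanish on $B_r$. It is the projection associated to $\F_r$. On the velocity component it is the multiplication by $\1_{B_r}$. For $\phi\in H^1$, the function $Q_r\phi$ equals $\phi$ on $B_r$ and solves $A\psi=0$ outside. For smooth $\phi$, let
\[
j_r(\phi)=\partial_n\phi-\partial_n^+Q_r\phi\qquad\text{on }\partial B_r,
\]
where $n$ is the outer normal of $B_r$ and $\partial_n^+$ is computed from outside.

\begin{Lemma}\label{hadamard}
For smooth $f$ and $\phi$,
\[
\dual f{Q_r\phi}_{H^1}=\int_{B_r}fA\phi+\int_{\partial B_r}f\,j_r(\phi),\qquad
\frac{\d}{\d r}\norm{Q_r\phi}^2_{H^1}=\int_{\partial B_r}j_r(\phi)^2 .
\]
\end{Lemma}
\begin{proof}
The first identity is Green's formula on both sides of the circle. The second is Hadamard's variational formula, whose proof we recall. Let $\psi_r$ be the restriction of $Q_r\phi$ to the exterior, which depends smoothly on $r$. Differentiating the boundary condition gives $\frac{\d}{\d r}\psi_r=j_r(\phi)$ on $\partial B_r$. On the circle, $\phi$ and $\psi_r$ have the same values and the same tangential derivatives. Therefore
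\[
\frac{\d}{\d r}\norm{Q_r\phi}_{H^1}^2=\int_{\partial B_r}\big((\partial_n\phi)^2-(\partial_n\psi_r)^2\big)-2\int_{\partial B_r}j_r(\phi)\,\partial_n\psi_r=\int_{\partial B_r}j_r(\phi)^2.\qedhere
\]
\end{proof}

Next we reduce to finite dimensions, keeping $R$ fixed. Let $\Pi_n$ be the projection on the Fourier modes of size at most $n$, and let $c_n=1-1/n$, with $n\ge2$. Let $\Psi'$ be a copy of $\Psi^R$, independent of everything else. We set
\[
Z^n=c_n\Pi_nZ+(1-c_n^2\Pi_n)^{1/2}\Psi',\qquad b^n=c_n\Pi_nb .
\]
Then $Z^n$ is stationary, and it solves \eqref{Zeq} with force $b^n$ and a new white noise.

\begin{Lemma}\label{regular}
The law of $\bm Z^n(0)$ is $F\mu$, where $F$ is a smooth function of $x=\Pi_n\bm u$. The functions $F$, $1/F$ and each derivative of $F$ are $O(e^{C|x|})$, with constants depending on $n$ and $R$. If $H_r^n$ is the entropy of $F\mu$ relative to $\mu$ on $\F_r$, then $H_r^n\to H_r$ as $n\to\infty$.
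\end{Lemma}
\begin{proof}
In orthonormal coordinates on the range of $\Pi_n$ in $\H^1$, we have $F(x)=\E\,\mathsf M(x,y+y')$. Here $\mathsf M$ is the Mehler kernel of parameter $c_n$, the variable $y=\Pi_n\bm\Psi^R(0)$ is a standard Gaussian, and $y'=\Pi_n\bm z(0)$ is bounded. The logarithm of $\mathsf M$ is a quadratic polynomial, so
\[
\big|\log\mathsf M(x,y+y')-\log\mathsf M(x,y)\big|\le C(1+|x|+|y|).
\]
Under the probability $\mathsf M(x,y)\,\d\P$, the variable $y$ is Gaussian with mean $c_nx$ and variance $1-c_n^2$. This gives the upper and lower bounds on $F$. Derivatives only add polynomial factors.

By \eqref{finite}, $\bm Z(0)$ has a density $F_\infty\in L\log L$. The function $F$ is the image of $F_\infty$ under a Markov operator that preserves $\mu$, and these operators converge strongly to the identity in $L^1(\mu)$. Choose a convex $\Phi$ with $\Phi(s)/(s\log s)\to\infty$ and $\Phi(F_\infty)\in L^1(\mu)$. By Jensen's inequality, the $\mu$-integral of $\Phi(\E_\mu[F|\F_r])$ is bounded in $n$. Uniform integrability then gives $H_r^n\to H_r$.
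\end{proof}

For the moment we fix $n$, and evaluate all functions of the state at $\bm Z^n(0)$. Let $\nabla$ be the gradient in $\H^1(\mathbb T_R)$. In the hyperbolic case its components are $\nabla_u$ and $\nabla_v$; in the parabolic case $\nabla_u=\nabla$. Let $\bar b=\E[b^n(0)|\bm Z^n(0)]$. It is a bounded function of $\Pi_n\bm Z^n(0)$, because the other modes are independent of $(\Pi_nZ^n,b^n)$. Define the probability current
\[
\mathcal J=
\begin{cases}
\big(\nabla_vF,\ -A\nabla_uF-\nabla_vF-F\bar b\big)&\text{for \eqref{wave}},\\
-A\nabla F-F\bar b&\text{for \eqref{heat}},
\end{cases}
\]
and let $\mathcal J_u$ be its first component. We claim that
\begin{equation}\label{stationary}
\int\dual{\mathcal J}{\nabla G}_{\H^1}\,\d\mu=0\qquad\text{for every }G\in W^{1,2}(\mu).
\end{equation}
If $G$ is a $C_b^\infty$ function of $\Pi_n\bm u$, this follows from It\^o's formula, stationarity and a Gaussian integration by parts. In the hyperbolic case we use here that $(u,v)\mapsto(v,-Au)$ is skew-adjoint on $\H^1$. The current belongs to $L^2(\mu)$, depends only on $\Pi_n\bm u$, and takes values in the range of $\Pi_n$. Hence the general case follows by conditioning on $\Pi_n\bm u$ and by density.

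Let $F_r=\E_\mu[F|\F_r]$. Let
\[
\phi_r=\E[\nabla F/F\,|\,\F_r],\qquad m_r=\E[\mathcal J_u/F\,|\,\F_r],\qquad\beta_r=\E[\bar b\,|\,\F_r],
\]
where the conditional expectations are taken under the law $F\mu$. These are trigonometric polynomials with random coefficients. We have $\nabla\log F_r=Q_r\phi_r$, and $\log F_r\in W^{1,2}(\mu)$ by Lemma \ref{regular}. Write $\phi_r^u$ for the first component of $\phi_r$, and define
\[
I_r=\E\int_{B_r}m_r^2,\qquad i_r=\E\int_{\partial B_r}m_r^2 .
\]
The quantity $I_r$ is the entropy production in $B_r$. Since $(m_r)$ is a martingale, Jensen's inequality shows that $I_r$ is nondecreasing and that
\begin{equation}\label{jensen}
\int_0^ri_s\,\d s\le I_r .
\end{equation}
Finally, for $r\ge1$ let $\V_r$ be the functional $\V_\eta$ with $\eta=\1_{B_{r-1/K}}$. It is $\F_r$-measurable, and its gradient $\V_r'$ is $\F_r$-measurable and supported in $\overline{B_r}$.

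\begin{Lemma}\label{balance}
For $1\le r\le R$,
\begin{gather}
I_r=\E\int_{\partial B_r}m_r\,j_r(\phi_r^u)-\E\int_{B_r}m_r\,\big(b^n-\V_r'(Z^n)\big),\label{flux}\\
\frac{\d}{\d r}H_r^n\ge\frac12\,\E\int_{\partial B_r}j_r(\phi_r^u)^2 .\label{bruijn}
\end{gather}
\end{Lemma}
\begin{proof}
Take $G=\log F_r$ in \eqref{stationary}, and condition on $\F_r$. In the hyperbolic case, $m_r$ is the second component of $\phi_r$, and we get
\[
\E\dual{m_r}{Q_r\phi^u_r}_{H^1}-\E\int_{B_r}(A\phi_r^u+m_r+\beta_r)\,m_r=0 .
\]
In the parabolic case we get $\E\dual{m_r}{Q_r\phi_r}_{H^1}=0$, and $A\phi_r=-m_r-\beta_r$. In both cases, Lemma \ref{hadamard} yields
\[
I_r=\E\int_{\partial B_r}m_r\,j_r(\phi^u_r)-\E\int_{B_r}m_r\beta_r .
\]
We may replace $\beta_r$ by $b^n$, since $m_r$ is $\F_r$-measurable. Taking $G=\V_r$ in \eqref{stationary} gives
\[
\E\int_{B_r}m_r\,\V_r'(Z^n)=0 .
\]
This proves \eqref{flux}.

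Under $\mu$, the process $x_r=\E_\mu[\Pi_n\bm u|\F_r]$ is a finite dimensional Gaussian process with independent increments. Its covariance $C_r=\Pi_nQ_r\Pi_n$ is $C^1$ in $r$, by Lemma \ref{hadamard}. The martingale $F_r$ is a smooth function of $x_r$, with gradient $F_r\phi_r$. It\^o's formula for $F_r\log F_r$ gives
\[
\frac{\d}{\d r}H_r^n=\frac12\,\E\dual{\dot C_r\phi_r}{\phi_r}_{\H^1}.
\]
By Lemma \ref{hadamard}, the first component contributes the right hand side of \eqref{bruijn}. The second component, if present, contributes $i_r/2\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{defect}]
Let $r_0=\sqrt R$ and
\[
e_n=\sup_{r_0\le r\le R}\E\norm{b^n-\V_r'(Z^n)}^2_{L^2(B_r)} .
\]
We first show that $e_n$ is small. As $n\to\infty$, $b^n\to b$ and $J_KZ^n\to J_KZ$ in $L^2(\P;L^2(\mathbb T_R))$. Since $p_K$ is Lipschitz, we may replace $(b^n,Z^n)$ by $(b,Z)$ in the limit, uniformly in $r$. By \eqref{a2},
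\[
\E\norm{b-N_K(Z)}^2_{L^2(B_R)}\les R^{-2}.
\]
On $B_r$, the difference $N_K(Z)-\V_r'(Z)$ is obtained by applying $J_K$ to the restriction of $p_K(J_KZ)$ to $B_{r+1/K}\setminus B_{r-1/K}$. This annulus has area $O(R/K)$. By H\"older's inequality and \eqref{n2},
\[
\E\norm{N_K(Z)-\V_r'(Z)}^2_{L^2(B_r)}\les(R/K)^{1/2}R\,\ell^{2k}.
\]
Since $K\ge R^5$, we conclude that $\limsup_ne_n\les R^{-1/2}$.

Write $\dot H_r^n$ for the derivative in $r$. Lemma \ref{balance} and the Cauchy--Schwarz inequality give $I_r\le(2i_r\dot H^n_r)^{1/2}+(I_re_n)^{1/2}$, and hence
\begin{equation}\label{HS}
I_r\le2\,(2\,i_r\dot H_r^n)^{1/2}+e_n\qquad\text{for }r_0\le r\le R .
\end{equation}
Let $\zeta(r)=1$ for $r\le r_0$, and $\zeta(r)=\log(R/r)/\log(R/r_0)$ for $r_0\le r\le R$. Then $\omega=-(\zeta^2)'$ is a probability density on $[r_0,R]$. Integrating \eqref{HS} against $\omega=2\zeta|\zeta'|$, we get
\[
\int\omega I_r\,\d r\le\frac12\int_0^R\zeta^2\,i_r\,\d r+16\int_{r_0}^R(\zeta')^2\dot H_r^n\,\d r+e_n .
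\]
By Fubini's theorem and \eqref{jensen}, $\int_0^R\zeta^2i_r\,\d r\le\int\omega I_r\,\d r$, so the first term can be absorbed on the left. We now use that $I_r$ is nondecreasing and that $|\zeta'|=2/(r\log R)$, and we integrate by parts. This gives
\[
I_{r_0}\le\frac{128}{(\log R)^2}\Big(\frac{H^n_R}{R^2}+2\int_{r_0}^R\frac{H_r^n}{r^3}\,\d r\Big)+2e_n .
\]
We have $0\le H_r^n\le H_R^n$, so Lemma \ref{regular} allows us to pass to the limit in the integral. By Proposition \ref{entropy},
\begin{equation}\label{small}
\limsup_{n\to\infty}I_{r_0}\les(\log R)^{-1/2}.
\end{equation}

Let $D_R^n(G,h)$ be defined as $D_R(G,h)$, with $(Z^n,b^n)$ in place of $(Z,b)$. A Gaussian integration by parts in the direction $(0,h)$, respectively $h$, shows that
\[
|D^n_R(G,h)|=\big|\E[G\,\dual{m_{r_0}}h]\big|\le\norm G_{L^\infty}\norm h_{L^2}\,I_{r_0}^{1/2}.
\]
Since $D_R^n(G,h)\to D_R(G,h)$ as $n\to\infty$, the result follows from \eqref{small}.
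\end{proof}

\subsection{Identification of the invariant measures}
It remains to send $R$ to infinity.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $G$ and $h$. By Proposition \ref{defect}, $D_R(G,h)\to0$ as $R\to\infty$. By Proposition \ref{approx}, we can pass to the limit in the definition of $D_R$. For \eqref{heat}, the resulting identity is exactly \eqref{gibbs}.

For \eqref{wave}, let $v=u_t(0)$ and write $u$ for $u(0)$. We obtain
\[
\E[\partial_{(0,h)}G(u,v)]=\E[\dual vhG(u,v)] .
\]
Apply this to the real and imaginary parts of $e^{is\dual vh}G_0(u)$, where $G_0$ is a cylinder function. The function $f(s)=\E[e^{is\dual vh}G_0(u)]$ then satisfies $f'(s)=-s\norm h_{L^2}^2f(s)$, and so
\[
\E[e^{i\dual vh}G_0(u)]=e^{-\frac12\norm h^2_{L^2}}\,\E G_0(u).
\]
Thus $v$ is a white noise independent of $u$.

Now let $G_0(u)=g(\dual u{f_1},\dots,\dual u{f_n})$, and apply It\^o's formula to the process $\dual{u_t}hG_0(u)$. By stationarity, its drift has mean zero:
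\[
\E\Big[\dual vh\sum_i\partial_ig\,\dual v{f_i}\Big]=\E\big[G_0(u)\,\dual{v+Au+\wick{p(u)}}h\big].
\]
We integrate out $v$. The left hand side becomes $\E[\partial_hG_0(u)]$, and the term containing $v$ on the right disappears. This is \eqref{gibbs}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) is immediate from Theorem \ref{main}.

For (ii), let $\bar F$ be the almost sure limit of the time averages, given by Birkhoff's theorem. It is also the limit of the averages over $[-T,0]$. Hence it is invariant under time shifts and $\mathscr G_t$-measurable for every $t$. Suppose that $\bar F$ is not a.s.\ constant, and let $E=\{\bar F>\E\bar F\}$, so that $0<\P(E)<1$.

Under $\P(\cdot|E)$ and under $\P(\cdot|E^c)$, the noise $\xi$ is still a white noise for $(\mathscr G_t)$, and $u$ is still a tempered stationary solution. By Theorem \ref{main}, both conditional laws of $u(0)$ are Gibbs measures. The law of $u(0)$ is a convex combination of the two and is a pure phase, so all three coincide. In the hyperbolic case, the theorem also determines the conditional law of $u_t(0)$ given $u(0)$. Therefore $\bm u(0)$ has the same law under $\P$ and under $\P(\cdot|E)$, and
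\[
\E[\bar F|E]=\E[F(\bm u(0))|E]=\E F(\bm u(0))=\E\bar F .
\]
This contradicts the definition of $E$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHZ} S. Albeverio, R. H\o egh-Krohn, B. Zegarli\'nski, \emph{Uniqueness of Gibbs states for general $P(\varphi)_2$-weak coupling models by cluster expansion}, Comm. Math. Phys. 121 (1989).
\bibitem{AKR} S. Albeverio, Yu. Kondratiev, M. R\"ockner, \emph{Ergodicity for the stochastic dynamics of quasi-invariant measures with applications to Gibbs states}, J. Funct. Anal. 149 (1997).
\bibitem{BDL} N. Barashkov, G. Di Ges\`u, P. Laarne, \emph{$L^2$ convergence rates for singular stochastic wave dynamics}, arXiv:2610.17815.
\bibitem{BL} N. Barashkov, P. Laarne, \emph{Invariance of $\phi^4$ measure under nonlinear wave and Schr\"odinger equations on the plane}, arXiv:2211.16111.
\bibitem{BDW} R. Bauerschmidt, B. Dagallier, H. Weber, \emph{Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics}, preprint (2025).
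\bibitem{Cz} A. Czernik, \emph{Uniqueness of invariant measures for mean-field stochastic damped wave and heat equations}, arXiv:2611.19914.
\bibitem{DPD} G. Da Prato, A. Debussche, \emph{Strong solutions to the stochastic quantization equations}, Ann. Probab. 31 (2003).
\bibitem{F82} J. Fritz, \emph{Stationary measures of stochastic gradient systems, infinite lattice models}, Z. Wahrsch. Verw. Gebiete 59 (1982).
\bibitem{F86} J. Fritz, \emph{On the stationary measures of anharmonic systems in the presence of a small thermal noise}, J. Stat. Phys. 44 (1986).
\bibitem{GJS} J. Glimm, A. Jaffe, T. Spencer, \emph{Phase transitions for $\phi^4_2$ quantum fields}, Comm. Math. Phys. 45 (1975).
\bibitem{GH} M. Gubinelli, M. Hofmanov\'a, \emph{Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space}, Comm. Math. Phys. 368 (2019).
\bibitem{GKO} M. Gubinelli, H. Koch, T. Oh, \emph{Renormalization of the two-dimensional stochastic nonlinear wave equations}, Trans. Amer. Math. Soc. 370 (2018).
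\bibitem{GKOT} M. Gubinelli, H. Koch, T. Oh, L. Tolomeo, \emph{Global dynamics for the two-dimensional stochastic nonlinear wave equations}, Int. Math. Res. Not. (2022).
\bibitem{GRS} F. Guerra, L. Rosen, B. Simon, \emph{The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics}, Ann. of Math. 101 (1975).
\bibitem{Ho} R. Holley, \emph{Free energy in a Markovian model of a lattice spin system}, Comm. Math. Phys. 23 (1971).
\bibitem{HS} R. Holley, D. Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}, Comm. Math. Phys. 55 (1977).
\bibitem{MRS} J. Mattingly, M. Romito, L. Su, \emph{The Gaussian structure of the singular stochastic Burgers equation}, Forum Math. Sigma 10 (2022).
\bibitem{MW} J.-C. Mourrat, H. Weber, \emph{Global well-posedness of the dynamic $\Phi^4$ model in the plane}, Ann. Probab. 45 (2017).
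\bibitem{OTWZ} T. Oh, L. Tolomeo, Y. Wang, G. Zheng, \emph{Hyperbolic $P(\Phi)_2$-model on the plane}, Comm. Math. Phys. 406 (2025).
\bibitem{RZZ} M. R\"ockner, R. Zhu, X. Zhu, \emph{Ergodicity for the stochastic quantization problems on the 2D-torus}, Comm. Math. Phys. 352 (2017).
\bibitem{T20} L. Tolomeo, \emph{Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise}, Comm. Math. Phys. 377 (2020).
\bibitem{T23} L. Tolomeo, \emph{Ergodicity for the hyperbolic $P(\Phi)_2$-model}, arXiv:2310.02190.
\bibitem{TW} P. Tsatsoulis, H. Weber, \emph{Spectral gap for the stochastic quantization equation on the 2-dimensional torus}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\end{thebibliography}

\end{document}
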